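\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{ip}{Inverse Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Spectra and Densities of States of Ergodic Operators]{The Spectra and Densities of States of Ergodic and Almost Periodic Schr\"odinger Operators via Chains of Interpolation Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Thouless formula, the density of states of an ergodic Jacobi matrix has a logarithmic potential that is bounded below, and the spectrum has positive capacity near each of its points. We prove the converse statements. Up to a dilation, every compactly supported probability measure with such a potential is the density of states of an ergodic discrete Schr\"odinger operator, and every compact set with this capacity property is the spectrum of a limit-periodic one. We also determine which sets containing a half-line are spectra of almost periodic continuum Schr\"odinger operators.

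The method resembles the functional model with which Volberg--Yuditskii and Damanik--Yuditskii disproved the Kotani-Last conjecture. The operator is obtained from the reproducing kernels of a chain of subspaces parametrized by a compact group. Where they use character-automorphic Hardy spaces, we use Newton interpolation spaces over an odometer. No KAM iteration is needed, and this allows us to reach the sharp conditions.
\end{abstract}

\maketitle

\section{Introduction}\label{s.1}

\subsection{Motivation and Background}

An ergodic family of Jacobi matrices is given by an invertible ergodic transformation $T$ of a probability space $\Omega$ and bounded measurable functions $a:\Omega\to(0,\infty)$, $b:\Omega\to\R$ with $\log a$ integrable. With $a_n=a(T^n\theta)$ and $b_n=b(T^n\theta)$, the operators act in $\ell^2(\Z)$ by
$$
[J_\theta\varphi](n)=a_{n+1}\varphi(n+1)+b_n\varphi(n)+a_n\varphi(n-1).
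$$
We call $t=\exp\E(\log a)$ the \emph{mean hopping}. If $a\equiv t$, we write $J_\theta=t\Delta+V_\theta$. Up to the factor $t$, this is a discrete Schr\"odinger operator. The family is almost periodic if $T$ is a minimal translation of a compact abelian group and $a,b$ are continuous. A sequence or a continuous function is limit-periodic if it is a uniform limit of periodic ones.

The density of states $\nu$ is the average of the spectral measures of $\delta_0$, and its support $K$ is the almost sure spectrum. The Thouless formula relates $\nu$ to the Lyapunov exponent $\gamma\ge0$:
\begin{equation}\label{e.thouless}
u_\nu(z):=\int\log|z-y|\,d\nu(y)=\gamma(z)+\log t\ge\log t ;
\end{equation}
see \cite{AS83,CS83,S07}. Thus $u_\nu$ is bounded below and $t\le\capa K$. Moreover, every restriction of $\nu$ has finite energy, so $K$ has the following property.

\begin{defi}
A non-empty closed set in $\R$ is \emph{potentially perfect} if every open interval that meets it does so in a set of positive logarithmic capacity.
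\end{defi}

The basic question is whether there are any further restrictions.

\begin{ip}
Which measures are densities of states of ergodic operators? Which sets are spectra of almost periodic operators?
\end{ip}

Partial answers have come from three directions. First, Carmona and Kotani \cite{CK87} and Hur and Remling \cite{HR12} showed that \eqref{e.thouless} is the only restriction if one asks merely for a shift-invariant probability measure on Jacobi matrices. Approximation by periodic operators gives neither ergodicity nor constant $a$. One cannot simply pass to an ergodic component, since the components may have different densities of states.

Second, there is the theory of reflectionless operators. Sodin and Yuditskii \cite{SY95,SY97} proved that homogeneous sets (with finite total gap length in the continuum case) are spectra of almost periodic operators. This approach requires spectra of positive Lebesgue measure, and even then it may fail. Volberg and Yuditskii \cite{VY14} for Jacobi matrices, and Damanik and Yuditskii \cite{DY16} in the continuum, found Widom sets for which no reflectionless operator is almost periodic.

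Third, Craig \cite{C83}, Bellissard, Lima and Scoppola \cite{BLS83}, and P\"oschel \cite{P83} used KAM schemes to construct operators $t\Delta+V$ with small $t$ and prescribed eigenvalues $d_j$; see also \cite{DG11}. P\"oschel's limit-periodic examples, with an interval and with a Cantor set as spectrum, are the closest predecessors of our results. These schemes work in all dimensions, but they need a lower bound for the individual divisors $|d_i-d_j|$ that is, at the least, subexponential in $|i-j|$. This is stronger than what \eqref{e.thouless} requires; see Remark~\ref{r.sharp}.

Our purpose is to show that the conditions coming from \eqref{e.thouless} are in fact sufficient.

\subsection{Setting and Main Results}

A \emph{gap} of a compact set in $\R$ is a bounded component of its complement. The \emph{gap labels} of a measure $\nu$ are the numbers $\nu((-\infty,y])$ with $y$ in a gap of $\supp\nu$.

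\begin{theorem}\label{t.dos}
For a compactly supported probability measure $\nu$ on $\R$, the following are equivalent:
\begin{itemize}
\item[{\rm(a)}] $u_\nu$ is bounded below.
\item[{\rm(b)}] $\nu$ is the density of states of an ergodic family of Jacobi matrices.
\item[{\rm(c)}] For all sufficiently small $t>0$, $\nu$ is the density of states of an ergodic family $t\Delta+V_\theta$.
\end{itemize}
The potentials in {\rm(c)} can be chosen limit-periodic if and only if all gap labels of $\nu$ are rational. If $u_\nu$ is continuous, then every $t>0$ with $\log t<\min u_\nu$ is the mean hopping of a family as in {\rm(b)}.
\end{theorem}

\begin{theorem}\label{t.spec}
For a compact set $K\subset\R$, the following are equivalent:
\begin{itemize}
\item[{\rm(a)}] $K$ is potentially perfect.
\item[{\rm(b)}] $K$ is the almost sure spectrum of an ergodic family of Jacobi matrices.
\item[{\rm(c)}] For all sufficiently small $t>0$, there is a limit-periodic $V$ with $\sigma(t\Delta+V)=K$.
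\end{itemize}
In this case, for every $t\in(0,\capa K)$ there is a limit-periodic Jacobi matrix with spectrum $K$, mean hopping $t$, and $\inf a_n>0$.
\end{theorem}

The operators we construct for these two theorems have pure point spectrum for every $\theta$. In the continuum we consider $L_q=-\frac{d^2}{dx^2}+q$ in $L^2(\R)$.

\begin{theorem}\label{t.cont}
Let $S\subset\R$ be closed, bounded below, and contain a half-line. The following are equivalent:
\begin{itemize}
\item[{\rm(a)}] $S$ is potentially perfect.
\item[{\rm(b)}] $S$ is the almost sure spectrum of an ergodic family $L_{q_\theta}$ with bounded potentials.
\item[{\rm(c)}] $S=\sigma(L_q)$ for a real-analytic limit-periodic $q$.
\end{itemize}
\end{theorem}

In particular, the sets in \cite{DY16} that carry no almost periodic reflectionless potential are nevertheless spectra of limit-periodic potentials. So is the union of a half-line with any compact potentially perfect set, however thin.

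\begin{remark}\label{r.sharp}
(a) The range $t<\capa K$ in Theorem~\ref{t.spec} cannot be enlarged. Larger values contradict \eqref{e.thouless}. If $t=\capa K$, then \eqref{e.thouless} forces $\nu$ to be the equilibrium measure. Hence $\gamma=0$ almost everywhere on $K$, and by Kotani theory almost every $J_\theta$ is reflectionless on $K$. For the sets of \cite{VY14} mentioned above, this excludes almost periodicity.

(b) If $|d_i-d_j|\ge e^{-o(|i-j|)}$, as in the KAM constructions, then the distribution of the $d_j$ satisfies $\nu(I)=o(1/\log|I|^{-1})$ for short intervals $I$. Now add to Lebesgue measure on $[0,1]$ the mass $2^{-n}$, spread uniformly over $[2^{-n},2^{-n}+e^{-2^n}]$, for each $n\ge3$, and normalize. This measure violates the estimate, but it has no gaps and its potential is bounded below. By Theorem~\ref{t.dos} it is the density of states of a limit-periodic operator. Compare the work of Gan and Kr\"uger \cite{GK11} on the optimality of log-H\"older continuity.

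(c) We do not determine the exact range of $t$ when $a$ is required to be constant, and we do not treat continuum spectra that contain no half-line.
\end{remark}

A scheme similar to ours appears in \cite{SY97,VY14,DY16}. There the operator is realized as multiplication by the spectral variable, and the half-lines correspond to a chain of Hardy spaces. The shift acts on a compact group that parametrizes the chains, and the coefficients are expressed through reproducing kernels. Almost periodicity holds when the kernels depend continuously on the group element.

We use a different chain. Our $L^2$ space lives on the prescribed eigenvalues, and the subspaces are spanned by Newton interpolation polynomials. Only \emph{products} of consecutive divisors then occur, and these are controlled by $u_\nu$. For finite matrices, the underlying factorization is that of the bidiagonal coordinates of Leite, Saldanha and Tomei \cite{LST08}.

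\subsection{Structure of the Paper}

In Section~\ref{s.2} we distribute a given measure along the orbits of an odometer. In Section~\ref{s.3} we build the chain of subspaces and its Jacobi matrix, and choose the norm so that $a$ is constant. Section~\ref{s.4} contains the continuum construction. The three theorems are deduced in Section~\ref{s.5}.

\section{Arranging a Measure Along the Orbits of an Odometer}\label{s.2}

\subsection{Measures with Rational Gap Labels}

\begin{lemma}\label{l.rational}
Let $\sigma$ be a compactly supported probability measure without atoms, and let $0<\varepsilon<1$. There is a function $h$ with $|h-1|\le\varepsilon$ such that $h\sigma$ is a probability measure with rational gap labels.
\end{lemma}

\begin{proof}
Enumerate the gaps and cut the line successively at their midpoints. Suppose that the pieces produced by the first $n-1$ cuts have rational masses. The next cut divides one piece into two parts of positive mass. Multiply the measure on these parts by two constants, arbitrarily close to $1$, so that both masses become rational and their sum is unchanged. This preserves all earlier labels. If the constants tend to $1$ fast enough, the product of the multipliers converges uniformly to the desired $h$.
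\end{proof}

\begin{lemma}\label{l.measure}
Let $K$ be compact and potentially perfect, and let $0<t<\capa K$. There is a probability measure $\nu$ with support $K$ and rational gap labels such that $u_\nu$ is continuous and $u_\nu>\log t$ on $K$.
\end{lemma}

\begin{proof}
We use two standard facts \cite{ST97}. A compactly supported measure of finite energy has restrictions of almost full mass with continuous potential. A potential that is continuous on the support of its measure is continuous everywhere.

Fix $R>\operatorname{diam}K$ and put $v_\sigma(x)=\int\log(R/|x-y|)\,d\sigma(y)$. The kernel is positive on $K\times K$. Let $\sigma_0$ be a restriction of the equilibrium measure of $K$ with mass at least $1-\varepsilon$ and continuous potential. By Frostman's theorem, $v_{\sigma_0}\le\log(R/\capa K)$ on $K$.

Enumerate the open intervals $I_n$ with rational endpoints that meet $K$. Choose non-zero measures $\sigma_n$ on $K\cap \overline{I_n}$ with continuous potentials, scaled so that
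$$
\sum_{n\ge1}\big(\|\sigma_n\|+\max_Kv_{\sigma_n}\big)\le\varepsilon .
$$
Then $\sigma=\sum_{n\ge0}\sigma_n$ has support $K$ and a continuous potential. Normalize $\sigma$ and apply Lemma~\ref{l.rational}. The resulting measure satisfies $\nu\le c\sigma$ with $c=(1+\varepsilon)/(1-\varepsilon)$. The functions $v_\nu$ and $v_{c\sigma-\nu}$ are lower semicontinuous and have a continuous sum, so $v_\nu$ is continuous. Finally,
$$
u_\nu=\log R-v_\nu\ge\log R-c\big(\log(R/\capa K)+\varepsilon\big)\quad\text{on }K,
$$
which exceeds $\log t$ for small $\varepsilon$.
\end{proof}

\subsection{A Separated Sequence}

We use a van der Corput sequence with permuted digits; compare \cite{F81,P83}. Every integer divides infinitely many Fibonacci numbers. Choose Fibonacci numbers $p_n\ge8$ with $n\mid p_n$, and let $r_n$ be the Fibonacci number preceding $p_n$. Then $1/2<r_n/p_n\le5/8$. Put $Q_0=1$ and $Q_n=p_1\cdots p_n$.

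From now on, $\Omega=\prod_{n\ge1}\{0,\dots,p_n-1\}$ is the compact group with addition with carry. It is equipped with Haar measure and the minimal, uniquely ergodic map $T\theta=\theta+1$. Let $\pi_n(i)\in\{0,\dots,p_n-1\}$ be the residue of $r_ni$ modulo $p_n$, and set
$$
\xi(\theta)=\sum_{n\ge1}\frac{\pi_n(\theta_n)}{Q_n}.
$$
Each $\pi_n$ is a permutation. Hence the continuous map $\xi$ sends Haar measure to Lebesgue measure on $[0,1]$.

\begin{lemma}\label{l.sep}
We have $|\xi(\theta+m)-\xi(\theta)|\ge1/(48m)$ for all $\theta\in\Omega$ and $m\ge1$.
\end{lemma}

\begin{proof}
Here $\|\cdot\|$ is the distance to $\Z$. For $(r,p)=(r_n,p_n)$ we first show that
\begin{equation}\label{e.fib}
\|er/p\|\ge\frac1{6e},\qquad 1\le e<p .
\end{equation}
We may assume that $e\le p/2$. Write $er=kp+u$ with $|u|\le p/2$. The integer $k^2+ke-e^2$ is non-zero, and $|r^2+rp-p^2|=1$. Thus
$$
p^2\le p^2|k^2+ke-e^2|=\big|e^2(r^2+rp-p^2)-ue(2r+p)+u^2\big|\le\tfrac12p^2+3p|u|e,
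$$
which gives \eqref{e.fib}.

Let $\xi_n(\theta)=Q_n\sum_{l>n}\pi_l(\theta_l)/Q_l\in[0,1]$ and $\Delta_n=\xi_n(\theta+m)-\xi_n(\theta)$. Let $e_n$ be the amount added to the $n$-th digit, including the carry, when $m$ is added to $\theta$. Modulo $1$,
$$
Q_n\Delta_0\equiv\Delta_n,\qquad\Delta_{n-1}\equiv(r_ne_n+\Delta_n)/p_n .
$$
In particular, $|\Delta_0|\ge\|\Delta_n\|/Q_n$ for every $n$.

Choose $n$ with $Q_{n-1}\le m<Q_n$. Then $1\le e_n\le p_n$, $e_nQ_{n-1}\le2m$, and $e_{n+1}\in\{0,1\}$. If $e_{n+1}=0$, then $\Delta_n=0$. If $e_{n+1}=1$, then $p_{n+1}\Delta_n$ is within $1$ of either $r_{n+1}$ or $r_{n+1}-p_{n+1}$, and so $1/4\le|\Delta_n|\le3/4$.

Suppose that $e_n<p_n$. Since $\|r_ne_n/p_n\|\ge1/p_n$ and $|\Delta_n|\le3/4$, we get
$$
\|\Delta_{n-1}\|\ge\tfrac14\|r_ne_n/p_n\|\ge\frac1{24e_n},
$$
and therefore $|\Delta_0|\ge1/(48m)$. If instead $e_n=p_n$, then $e_{n+1}=1$ and $Q_n\le2m$, so $|\Delta_0|\ge1/(4Q_n)\ge1/(8m)$.
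\end{proof}

\begin{prop}\label{p.arrange}
Let $\nu$ be a compactly supported probability measure without atoms. There is a Borel function $d:\Omega\to\supp\nu$, continuous if the gap labels of $\nu$ are rational, such that $d_j=d(\theta+j)$ has the following properties.
\begin{itemize}
\item[{\rm(a)}] The distribution of $d$ is $\nu$, and $\frac1\ell\sum_{m=1}^\ell\delta_{d_{\pm m}}\to\nu$ weakly, uniformly in $\theta$.
\item[{\rm(b)}] For $i\ne j$, the interval between $d_i$ and $d_j$ has $\nu$-measure at least $1/(48|i-j|)$.
\item[{\rm(c)}] If $f\ge0$ is non-decreasing to the left of $d_j$ and non-increasing to the right of $d_j$, then
$$
\sum_{m=1}^\ell f(d_{j\pm m})\le48\,\ell\int f\,d\nu .
$$
\end{itemize}
\end{prop}

\begin{proof}
Let $F(y)=\nu((-\infty,y])$. We choose $d(\theta)\in\supp\nu$ with $F(d(\theta))=\xi(\theta)$. In general we take the smallest such point.

If the labels are rational, we proceed differently. The first $n$ digits of $\theta$ confine $\xi(\theta)$ to an interval $[i/Q_n,(i+1)/Q_n]$. Let $K_n(\theta)$ be the closure of the set of $y\in\supp\nu$ with $F(y)$ in the interior of this interval. These sets are non-empty and nested. If $y<y'$ belonged to all of them, then $(y,y')$ would be a gap with label $\xi(\theta)$. For large $n$ this label is a multiple of $1/Q_n$, hence an endpoint of the interval. Then $K_n(\theta)$ lies on one side of the gap, a contradiction. So the intersection is a single point, which we call $d(\theta)$. By Dini's theorem the diameters of $K_n(\theta)$ tend to zero uniformly, and $d$ is continuous.

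Part (a) follows from $\{\xi<F(y)\}\subseteq\{d\le y\}\subseteq\{\xi\le F(y)\}$ and unique ergodicity. Part (b) is Lemma~\ref{l.sep}. For (c), arrange $d_j,d_{j\pm1},\dots,d_{j\pm\ell}$ in increasing order. Assign to $d_{j\pm m}$ the open interval between this point and its neighbor in the direction of $d_j$. These intervals are disjoint, each has measure at least $1/(48\ell)$, and $f\ge f(d_{j\pm m})$ on the one assigned to $d_{j\pm m}$.
\end{proof}

\section{Chains of Interpolation Spaces and Their Jacobi Matrices}\label{s.3}

In this section $u_\nu$ is bounded below, so that $\nu$ has no atoms, and $d$ is the function from Proposition~\ref{p.arrange}. All sequence spaces are real. We need the condition
\begin{equation}\label{e.P}
t^\ell\prod_{m=1}^\ell|d_j-d_{j\pm m}|^{-1}\le C\rho^\ell\quad\text{for all }\theta,\ j,\ \ell\ge1,
\end{equation}
for some $C<\infty$ and $\rho<1$.

\begin{lemma}\label{l.products}
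{\rm(a)} There is $C_1$ such that the left-hand side of \eqref{e.P} is at most $(C_1t)^\ell$.

{\rm(b)} If $u_\nu$ is continuous and $u_\nu>\log t$ on $\supp\nu$, then \eqref{e.P} holds.
\end{lemma}

\begin{proof}
Let $f_{M,x}(y)=(\log|x-y|^{-1}-M)_+$, so that
\begin{equation}\label{e.split}
\log|x-y|=\max\{\log|x-y|,-M\}-f_{M,x}(y).
\end{equation}
The integral $\int f_{0,x}\,d\nu$ is bounded for $x\in\supp\nu$. Hence (a) follows from Proposition~\ref{p.arrange}(c) with $f=f_{0,d_j}$.

For (b), choose $\varepsilon>0$ with $u_\nu\ge\log t+50\varepsilon$ on $\supp\nu$. By \eqref{e.split}, $\int f_{M,x}\,d\nu$ is continuous in $x$, and it decreases to zero as $M\to\infty$. By Dini's theorem it is at most $\varepsilon$ on $\supp\nu$ for some $M$. The truncated logarithms in \eqref{e.split} form a bounded equicontinuous family on $\supp\nu$, and their integrals are at least $u_\nu(x)$. Parts (a) and (c) of Proposition~\ref{p.arrange} therefore give
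$$
\sum_{m=1}^\ell\log|d_j-d_{j\pm m}|\ge\ell\,(u_\nu(d_j)-\varepsilon)-48\ell\varepsilon\ge\ell\,(\log t+\varepsilon)
$$
for all $\ell\ge\ell_0$, with $\ell_0$ independent of $\theta$ and $j$. Part (a) covers $\ell<\ell_0$.
\end{proof}

\subsection{The Chain of Subspaces}

Assume \eqref{e.P}. Let $D$ be multiplication by $(d_j)$ in $\ell^2(\Z)$, and let $B\delta_n=d_n\delta_n+t\delta_{n+1}$. Define lower triangular matrices with unit diagonal by
$$
U_{jn}=\frac{t^{j-n}}{\prod_{n\le m<j}(d_j-d_m)},\qquad \tilde U_{jn}=\frac{t^{j-n}}{\prod_{n<m\le j}(d_n-d_m)},\qquad j\ge n .
$$
On a half-line $j\ge0$, the columns of $U$ are, up to row and column factors, the values at the points $d_j$ of the Newton polynomials $\prod_{0\le m<n}(z-d_m)$. The entries above make sense on all of $\Z$.

\begin{lemma}\label{l.U}
The operators $U$ and $\tilde U$ are bounded uniformly in $\theta$, and
$$
\tilde U=U^{-1},\qquad DU=UB .
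$$
If $d$ is continuous, then $U$ is norm continuous in $\theta$.
\end{lemma}

\begin{proof}
By \eqref{e.P}, the entries of both matrices are bounded by $C\rho^{j-n}$ for $j>n$. This gives boundedness. It also gives continuity, because each diagonal is sampled from a continuous function on $\Omega$ when $d$ is continuous. For $j>n$,
$$
(\tilde UU)_{jn}=t^{j-n}\sum_{i=n}^j\ \prod_{n\le m\le j,\ m\ne i}\frac1{d_i-d_m}=0,
$$
since the sum is a divided difference of a constant. Thus the compressions of $U$ and $\tilde U$ to any finite interval are inverse to each other, and by triangularity so are $U$ and $\tilde U$. Finally, $(d_j-d_n)U_{jn}=tU_{j,n+1}$, which is $DU=UB$.
\end{proof}

The role of the Hardy spaces is now played by
$$
H_n=U\ell^2(\Z\cap(-\infty,n]).
$$
By Lemma~\ref{l.U}, these spaces are closed and increasing, each has codimension one in the next, their intersection is $\{0\}$, and their union is dense. Moreover,
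\begin{equation}\label{e.invariance}
DH_n\subseteq H_{n+1}.
\end{equation}

Let $w:\Omega\to[1/2,2]$ be a Borel function and $w_j=w(\theta+j)$. We use the norm $\|f\|_w^2=\sum_jw_jf(j)^2$, in which $D$ is still self-adjoint. Put
\begin{equation}\label{e.extremal}
h_n=\min\big\{\|Uf\|_w^2:\ f\in\ell^2(\Z\cap(-\infty,n]),\ f(n)=1\big\}.
\end{equation}
Let $f_n$ be the minimizer and $k_n=Uf_n$. Then $k_n$ spans $H_n\ominus H_{n-1}$, and $k_n/h_n$ is the reproducing kernel of the functional $Uf\mapsto f(n)$ on $H_n$. If $G_n$ is the compression of $U^*\operatorname{diag}(w_j)U$ to $\ell^2(\Z\cap(-\infty,n])$, then
\begin{equation}\label{e.kernel}
h_n^{-1}=\langle G_n^{-1}\delta_n,\delta_n\rangle,\qquad f_n=h_nG_n^{-1}\delta_n .
\end{equation}
The operators $G_n$ and $G_n^{-1}$ are uniformly bounded. Replacing $\theta$ by $\theta+1$ shifts all indices by one.

\begin{prop}\label{p.jacobi}
In the orthonormal basis $e_n=k_n/\sqrt{h_n}$, the operator $D$ is the Jacobi matrix with
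\begin{equation}\label{e.coeff}
a_{n+1}=t\sqrt{h_{n+1}/h_n},\qquad b_n=d_n+t\big(f_n(n-1)-f_{n+1}(n)\big).
\end{equation}
These matrices form an ergodic family with $\inf a>0$, mean hopping $t$, and density of states $\nu$. If $d$ and $w$ are continuous, then the matrices are limit-periodic and have spectrum $\supp\nu$ for every $\theta$.
\end{prop}

\begin{proof}
The $e_n$ form a basis by the properties of the chain. By \eqref{e.invariance} and self-adjointness, $Dk_n$ is a linear combination of $k_{n+1},k_n,k_{n-1}$. Apply $U^{-1}$ and compare the entries at $n+1$ and $n$ with those of
$$
Bf_n=t\delta_{n+1}+\big(d_n+tf_n(n-1)\big)\delta_n+\cdots .
$$
This gives \eqref{e.coeff}.

Expanding $G_n^{-1}$ in a Neumann series, we see from \eqref{e.kernel} that the coefficients are Borel functions of $\theta$. They are continuous if $d$ and $w$ are, and continuous functions on $\Omega$ generate limit-periodic sequences. Since $h_n$ is bounded above and below, $\inf a>0$. Also, $\log a-\log t$ is the coboundary of a bounded function, so the mean hopping is $t$.

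The spectral measure of $e_0$ is $\sum_j\mu_\theta(j,0)\delta_{d_j}$, where $\mu_\theta(j,n)=w_je_n(j)^2$. Parseval's identity gives $\sum_n\mu_\theta(j,n)=1$, and we have $\mu_\theta(j,n)=\mu_{\theta+j}(0,n-j)$. For bounded Borel $\varphi$, invariance of Haar measure yields
$$
\E\sum_j\varphi(d_j)\mu_\theta(j,0)=\E\Big(\varphi(d_0)\sum_j\mu_\theta(0,-j)\Big)=\int\varphi\,d\nu .
$$
So the density of states is $\nu$. The spectrum is the closure of $\{d_j\}$, which is $\supp\nu$ by Proposition~\ref{p.arrange}(a).
\end{proof}

\subsection{Choosing the Weight}

By \eqref{e.coeff}, we obtain a Schr\"odinger operator if $h_n$ is constant.

\begin{prop}\label{p.weight}
For all sufficiently small $t>0$, there is a Borel function $w:\Omega\to[1/2,2]$ for which $h_n=1$ for all $n$ and $\theta$. It is continuous if $d$ is.
\end{prop}

\begin{proof}
By Lemma~\ref{l.products}(a), condition \eqref{e.P} holds for small $t$, and $\eta=\sup_\theta\|U-I\|$ tends to zero with $t$. Assume $\eta\le1/2$. Testing \eqref{e.extremal} with $f=\delta_n$ gives $h_n\le w_n+2\eta^2\le5/2$. Hence $\|k_n\|^2\le5$ and $\|f_n\|\le5$ in the unweighted norm, and so $|k_n(n)-1|\le5\eta$. It follows that
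$$
\tfrac12\sum_{j\ne n}k_n(j)^2\le h_n-w_nk_n(n)^2\le w_n\big(1-k_n(n)^2\big)+2\eta^2 .
$$
Thus, with an absolute constant $C_2$,
\begin{equation}\label{e.neardelta}
\sum_j\big|k_n(j)^2-\delta_n(j)\big|\le C_2\eta .
\end{equation}
In particular, $|h_n-w_n|\le2C_2\eta$.

Let $\tilde w$ be a second weight, with corresponding $\tilde h_n$ and $\tilde k_n$. By \eqref{e.extremal},
$$
\sum_j(w_j-\tilde w_j)k_n(j)^2\le h_n-\tilde h_n\le\sum_j(w_j-\tilde w_j)\tilde k_n(j)^2 .
$$
Together with \eqref{e.neardelta}, this gives
$$
|(h_n-w_n)-(\tilde h_n-\tilde w_n)|\le C_2\eta\sup_\Omega|w-\tilde w| .
$$
For $C_2\eta\le1/4$, the map $w\mapsto1+w-h_0$ is therefore a contraction, in the supremum norm, of the space of Borel functions $\Omega\to[1/2,2]$. If $d$ is continuous, it preserves the continuous functions. At the fixed point, $h_0\equiv1$, and hence $h_n\equiv1$.
\end{proof}

\section{The Construction for Continuum Schr\"odinger Operators}\label{s.4}

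In the continuum, the divisors $d_i-d_j$ are replaced by Blaschke factors of the right half-plane. For distinct $\kappa,\kappa'\ge0$, let
$$
g(\kappa,\kappa')=\log\Big|\frac{\kappa+\kappa'}{\kappa-\kappa'}\Big|\ge0 .
$$
This section is devoted to the following result.

\begin{prop}\label{p.cont}
Let $\nu$ be a probability measure without atoms, with compact support in $[0,\infty)$ and rational gap labels. Suppose that
\begin{equation}\label{e.green}
\int g(\kappa,\kappa')\,d\nu(\kappa')\le C\kappa\quad\text{and}\quad\nu([0,\kappa])\le C\kappa\qquad\text{for all }\kappa>0 .
\end{equation}
Then there is a real-analytic limit-periodic $q$ with
$$
\sigma(L_q)=\{-\kappa^2:\kappa\in\supp\nu\}\cup[0,\infty).
$$
\end{prop}

\subsection{Multi-Soliton Potentials}

Let $F\subset\Z$ be finite. For $j\in F$, take distinct numbers $\kappa_j>0$ and real numbers $\lambda_j$. Write $g_{ij}=g(\kappa_i,\kappa_j)$ and put
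\begin{equation}\label{e.tau}
\tau(x)=\sum_{X\subseteq F}\exp\Big(\sum_{j\in X}(2\kappa_jx+\lambda_j)-2\sum_{i,j\in X,\ i<j}g_{ij}\Big),\qquad q=-2(\log\tau)''.
\end{equation}
We use two classical results.

(S1) (Kay and Moses \cite{KM56}.) The spectrum of $L_q$ is $\{-\kappa_j^2\}\cup[0,\infty)$. Let $\phi_j=\sqrt{2\kappa_j}\,e^{\kappa_jx+\lambda_j/2}$ and $\Gamma_{ij}=\int_{-\infty}^x\phi_i\phi_j$. Then $\tau=\det(I+\Gamma)$, and the components $\psi_j$ of $\psi=(I+\Gamma)^{-1}\phi$ are normalized eigenfunctions for the eigenvalues $-\kappa_j^2$.

Since $((I+\Gamma)^{-1})'=-\psi\psi^T$, this implies
\begin{equation}\label{e.mass}
\int_{-\infty}^x\psi_j^2=1-\big((I+\Gamma)^{-1}\big)_{jj}=\frac{\partial\log\tau(x)}{\partial\lambda_j}.
\end{equation}

(S2) (Lundina and Marchenko; see \cite{M91,HMR16}.) For fixed $\kappa_*$, the potentials \eqref{e.tau} with all $\kappa_j\le\kappa_*$ are uniformly bounded and equicontinuous on $\R$. Their locally uniform limits are real-analytic and reflectionless on $(0,\infty)$. In particular, the spectrum of every such limit contains $[0,\infty)$.

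\subsection{A Local Formula}

Let $d$ be the continuous function that Proposition~\ref{p.arrange} associates with $\nu$. Put $\kappa_j=d(\theta+j)$ and $\kappa_*=\max\supp\nu$. The $\kappa_j$ are distinct, so at most one of them vanishes, and $g(0,\cdot)=0$. Proposition~\ref{p.arrange}(c) and \eqref{e.green} give a constant $C_0$ with
\begin{equation}\label{e.gsum}
\sum_{m=1}^\ell g_{j,j\pm m}\le C_0\kappa_j\ell .
\end{equation}
We will place the $j$-th soliton near $jL$, where $L=3C_0+1$.

Let $s_j=1$ for $j\ge1$ and $s_j=-1$ for $j\le0$. Let $I_j$ be the set of integers strictly between $j$ and $1/2$, and let $\ell_j$ be its cardinality. For $x\in[0,L]$, define
\begin{gather*}
y_j=\exp\Big(-2\kappa_j|x-jL|+2\sum_{m\in I_j}g_{jm}\Big),\qquad v_j=\sqrt{2\kappa_jy_j},\\
M_{ij}=M_{ij}(\theta,x)=\frac{v_iv_j}{\kappa_i+s_is_j\kappa_j}.
\end{gather*}
We set $M_{ij}=0$ if $\kappa_i\kappa_j=0$. Finally, put $\varepsilon_j=e^{-2\kappa_j\ell_j}$.

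\begin{lemma}\label{l.M}
The following hold uniformly in $\theta$ and $x\in[0,L]$.
\begin{itemize}
\item[{\rm(a)}] $\sum_j\kappa_j\varepsilon_j$ converges uniformly, and $v_j^2\le2\kappa_j\varepsilon_j$.
\item[{\rm(b)}] If $\kappa_j>0$, then $|M_{ij}|^2=|M_{ji}|^2\le C\,\kappa_i\varepsilon_i\,\varepsilon_j/\kappa_j$.
\item[{\rm(c)}] $M$ is bounded in $\ell^2(\Z)$, and $M+M^*\ge0$. Hence $\|(I+M)^{-1}\|\le1$, and the same holds for all compressions of $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\alpha>0$. By Proposition~\ref{p.arrange}(b) and \eqref{e.green}, two indices with $\kappa_i,\kappa_j\le2\alpha$ are at distance at least $c/\alpha$. Summing a geometric series, we get
\begin{equation}\label{e.shell}
\sum_{j:\ \alpha\le\kappa_j\le2\alpha}\varepsilon_j\le C .
\end{equation}
Thus the indices with $\kappa_j<\alpha$ contribute at most $C\alpha$ to $\sum\kappa_j\varepsilon_j$. The remaining terms are bounded by $\kappa_*e^{-2\alpha\ell_j}$. This proves uniform convergence. Since $|x-jL|\ge L\ell_j$, \eqref{e.gsum} gives
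$$
y_j\le e^{-2\kappa_j\ell_j(L-C_0)}\le\varepsilon_j,
$$
and (a) follows.

Suppose that $s_i\ne s_j$ and $\ell_j\ge\ell_i$. Then $|i-j|\le2\ell_j+1$, so \eqref{e.gsum} yields
$$
\sqrt{y_j}\,e^{g_{ij}}\le e^{-\kappa_j\ell_j(L-3C_0)+C_0\kappa_j}\le e^{C_0\kappa_*}\sqrt{\varepsilon_j}.
$$
Since $|\kappa_i-\kappa_j|^{-1}=e^{g_{ij}}(\kappa_i+\kappa_j)^{-1}$, we obtain, for all $i,j$ with $\kappa_i\kappa_j>0$,
$$
|M_{ij}|\le C\sqrt{\varepsilon_i\varepsilon_j}\,\frac{\sqrt{\kappa_i\kappa_j}}{\kappa_i+\kappa_j}.
$$
This implies (b). Splitting the sum according to the dyadic size of $\kappa_j/\kappa_i$ and using \eqref{e.shell}, we also get $\sum_j|M_{ij}|\sqrt{\varepsilon_j}\le C\sqrt{\varepsilon_i}$. So $M$ is bounded by Schur's test.

The entries with $s_i\ne s_j$ are antisymmetric. The two diagonal blocks have entries $v_iv_j\int_0^\infty e^{-(\kappa_i+\kappa_j)s}\,ds$ and are therefore Gram matrices. Hence $M+M^*\ge0$.
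\end{proof}

We write $sv$ for the vector $(s_jv_j)$ and define
$$
W(\theta,x)=\langle(I+M)^{-1}sv,\,v\rangle .
$$

\begin{lemma}\label{l.W}
For each $x\in[0,L]$, the function $W(\cdot,x)$ is continuous on $\Omega$.
\end{lemma}

\begin{proof}
Let $\theta^{(k)}\to\theta$, and mark the corresponding objects by $(k)$. Each $v_j$ is continuous in $\theta$, so $v^{(k)}\to v$ in norm by Lemma~\ref{l.M}(a). If $\kappa_i>0$, then the $i$-th row of $M^{(k)}$ converges entrywise to that of $M$. By Lemma~\ref{l.M}(a),(b), it also converges in norm.

The vectors $f^{(k)}=(I+M^{(k)})^{-1}sv^{(k)}$ are bounded. Any weak limit point $f$ satisfies $((I+M)f)_i=s_iv_i$ whenever $\kappa_i>0$. If some $\kappa_i$ vanishes, then so do $v_i$ and the $i$-th row and column of $M$. Thus $f$ agrees with $(I+M)^{-1}sv$ except possibly at that index, and $\langle f,v\rangle=W(\theta,x)$. Since $v^{(k)}\to v$ in norm, the claim follows.
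\end{proof}

For $N\ge1$, let $\tau_N$ and $q_N$ be given by \eqref{e.tau} with
$$
F=\{j:|j|\le N,\ \kappa_j>0\},\qquad\lambda_j=-2\kappa_jjL+2\sum_{m\in F,\ m<j}g_{jm}.
$$
The next lemma is the usual exchange of particles and holes in a soliton determinant. The $\lambda_j$ have been chosen so that the outcome is local.

\begin{lemma}\label{l.flip}
Let $|n|<N$ and $x\in[nL,(n+1)L]$. Let $\tau_{N,n}(x)$ be the term of \eqref{e.tau} with $X=X_n:=\{j\in F:j\le n\}$, and let $M_N$ be the compression of $M(\theta+n,x-nL)$ to the indices in $F-n$. Then
$$
\tau_N(x)=\tau_{N,n}(x)\det(I+M_N).
$$
\end{lemma}

\begin{proof}
After shifting indices, we may take $n=0$ and let $F$ be the set of $j$ with $\kappa_j>0$ in an interval of integers containing $0$ and $1$. Write $X$ as the symmetric difference of $X_0$ and $Y$. The quotient of the terms belonging to $X$ and to $X_0$ is
$$
\exp\Big(\sum_{j\in Y}s_j\Big(2\kappa_jx+\lambda_j-2\sum_{m\in X_0\setminus\{j\}}g_{jm}\Big)-2\sum_{i,j\in Y,\ i<j}s_is_jg_{ij}\Big).
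$$
By the choice of $\lambda_j$, this equals $\prod_{j\in Y}y_j\prod_{i<j\in Y}e^{-2s_is_jg_{ij}}$. Now $M_{ij}=s_iv_iv_j/(s_i\kappa_i+s_j\kappa_j)$. By Cauchy's determinant formula, the last product is therefore the principal minor of $M$ on $Y$. Summing over $Y\subseteq F$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.cont}]
We first pass to the limit $N\to\infty$. The function $\log\tau_{N,n}$ is affine in $x$, and $\partial_xM_{ij}=s_iv_iv_j$. By Lemma~\ref{l.flip}, on $[nL,(n+1)L]$ we have
$$
q_N=-2\,\partial_x\langle(I+M_N)^{-1}sv_N,\,v_N\rangle,
$$
where $v_N$ is the corresponding truncation of $v(\theta+n,x-nL)$. By Lemma~\ref{l.M}(c), the inverses converge strongly, so the inner product tends to $W(\theta+n,x-nL)$. By (S2), the sequence $q_N$ is precompact for locally uniform convergence, and we have just identified the primitive of every limit point on each cell. Hence $q_N$ converges locally uniformly to a real-analytic function $q_\theta$, and
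$$
q_\theta(x)=-2\,\partial_xW(\theta+n,x-nL),\qquad x\in[nL,(n+1)L].
$$
In particular, $q_\theta(x+L)=q_{\theta+1}(x)$.

Next we prove limit-periodicity. The functions $q_\theta$ are uniformly bounded and equicontinuous. By Lemma~\ref{l.W}, the map $\theta\mapsto q_\theta|_{[0,L]}$ is therefore continuous into $C([0,L])$. It is uniformly continuous on the group $\Omega$, so $\theta\mapsto q_\theta$ is continuous in the supremum norm on $\R$. The average of $q_{\theta+\theta'}$ over the subgroup of those $\theta'$ whose first $k$ digits vanish has period $Q_kL$. These averages converge uniformly to $q_\theta$.

It remains to find the spectrum. By (S1) and strong resolvent convergence, $\sigma(L_{q_\theta})$ is contained in the stated set. By (S2), it contains $[0,\infty)$. The $\kappa_j$ are dense in $\supp\nu$, so it suffices to show that $-\kappa_j^2$ is an eigenvalue whenever $\kappa_j>0$.

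Let $\psi_{j,N}$ be the corresponding normalized eigenfunction of $L_{q_N}$, and take $x=nL$ with $|n|<N$. In the proof of Lemma~\ref{l.flip}, increasing $\lambda_j$ by $\delta$ multiplies $y_{j-n}$ by $e^{\delta}$ if $j>n$. If $j\le n$, it multiplies $y_{j-n}$ by $e^{-\delta}$ and $\tau_{N,n}$ by $e^{\delta}$. By \eqref{e.mass}, the number
$$
\big\langle(I+M_N)^{-1}M_N\delta_{j-n},\,\delta_{j-n}\big\rangle
$$
therefore equals $\int_{-\infty}^{nL}\psi_{j,N}^2$ for $n<j$, and $\int_{nL}^\infty\psi_{j,N}^2$ for $n\ge j$. By Lemma~\ref{l.M}, it is at most
$$
\|M_N\delta_{j-n}\|\le C\kappa_j^{-1/2}e^{-\kappa_j(|j-n|-1)},
$$
with $C$ independent of $N$. So no mass escapes to infinity as $N\to\infty$. The $\psi_{j,N}$ are also bounded in $H^2(\R)$, because the $q_N$ are uniformly bounded. A subsequence thus converges in $L^2(\R)$ to a normalized eigenfunction of $L_{q_\theta}$ with eigenvalue $-\kappa_j^2$.
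\end{proof}

\section{Proofs of the Main Theorems}\label{s.5}

\begin{proof}[Proof of Theorem~\ref{t.dos}]
Clearly (c) implies (b), and (b) implies (a) by \eqref{e.thouless}. If (a) holds, Propositions~\ref{p.jacobi} and~\ref{p.weight} give (c). If the gap labels are rational, then $d$ and $w$ are continuous and the potentials are limit-periodic.

Conversely, the gap labels of an almost periodic potential lie in the group generated by $1$ and its frequencies \cite{DS83}. For a limit-periodic sequence these numbers are rational.

The last assertion follows from Lemma~\ref{l.products}(b) and Proposition~\ref{p.jacobi} with $w\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.spec}]
Passing to the hull shows that (c) implies (b), and we saw in Section~\ref{s.1} that (b) implies (a). Assume (a). Lemma~\ref{l.measure} gives a measure with support $K$, continuous potential, and rational gap labels. Propositions~\ref{p.jacobi} and~\ref{p.weight} then yield (c).

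Given $t<\capa K$, choose the measure in Lemma~\ref{l.measure} for this value of $t$. Then \eqref{e.P} holds by Lemma~\ref{l.products}(b), and Proposition~\ref{p.jacobi} with $w\equiv1$ provides the required Jacobi matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.cont}]
Again (c) implies (b) by passing to the hull. Assume (b). By the continuum Thouless formula \cite{AS83,CS83}, the Lyapunov exponent is a non-negative subharmonic function on $\C$ whose Riesz measure is the density of states, and this measure has support $S$. By the Riesz decomposition, its restriction to any bounded interval has a potential that is bounded below. This gives (a).

Assume (a). After adding a constant to the potential, we may suppose that $[-1,\infty)\subseteq S$. The compact set $\tilde S=\{\kappa\ge0:-\kappa^2\in S\}$ contains $[0,1]$. The set $\tilde S\cap[1/2,\infty)$ is potentially perfect, since bi-Lipschitz maps preserve positivity of capacity. By Lemma~\ref{l.measure}, it is the support of a probability measure $\sigma$ with continuous potential. Put
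$$
\nu_0=\tfrac12\sigma+\chi_{[0,1]}(\kappa)\,\kappa\,d\kappa .
$$
This is a probability measure without atoms, its support is $\tilde S$, and $\nu_0([0,\kappa])\le C\kappa$.

For $\kappa\le1/4$ we have $g(\kappa,\cdot)\le C\kappa$ on $\supp\sigma$. For $\kappa\ge1/4$, the integral $\int g(\kappa,\cdot)\,d\sigma$ is bounded. Furthermore, $s\,g(1,s)$ is integrable on $[0,2]$ and bounded on $[2,\infty)$, so
$$
\int_0^1g(\kappa,\kappa')\,\kappa'\,d\kappa'=\kappa^2\int_0^{1/\kappa}s\,g(1,s)\,ds\le C\kappa .
$$
Thus $\nu_0$ satisfies \eqref{e.green}. Lemma~\ref{l.rational} makes the gap labels rational while preserving \eqref{e.green} and the support. Proposition~\ref{p.cont} now gives a real-analytic limit-periodic potential with spectrum $\{-\kappa^2:\kappa\in\tilde S\}\cup[0,\infty)=S$.
\end{proof}

\end{document}
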